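\documentclass[reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\SA}{\mathcal{SA}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\bA}{{\mathbf A}}
\newcommand{\bB}{{\mathbf B}}
\newcommand{\be}{{\mathbf e}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}

\begin{document}

\title[Agler decompositions and undecidability]{Agler decompositions, functional equations and undecidability: the Schur-Agler class of the tridisk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A matrix polynomial in one or two variables is in the Schur-Agler class exactly when it is contractive on the torus, and this can be checked by an algorithm. We show that in three variables there is no such algorithm, even for polynomials of one fixed size and degree with rational coefficients and supremum norm one. The Schur-Agler polynomials of that size and degree form a compact convex set which is not semialgebraic, nor definable in any o-minimal structure. The proof shows that Agler decompositions on the tridisk can be forced to solve linear functional equations on the circle.
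\end{abstract}

\maketitle

\section{Introduction}\label{S:Intro}

The {\em Schur class} of the polydisk $\DD^d$ consists of the holomorphic matrix-valued functions $S$ with $\|S\|_\infty\le 1$. The {\em Schur-Agler class} $\SA_d$ consists of those for which $\|S(T)\|\le 1$ whenever $T=(T_1,\dots,T_d)$ is a commuting tuple of strict contractions on a Hilbert space. For a polynomial one may equally well allow all commuting contractions. The basic structure theorem is due to Agler.

\begin{theorem}\label{T:Agler} (See \cite{Agler, BT}.) For a holomorphic matrix-valued function $S$ on $\DD^d$, the following are equivalent:
\begin{enumerate}
\item $S\in\SA_d$.
\item $S$ has an Agler decomposition, i.e., there are holomorphic operator-valued functions $H_1,\dots,H_d$ on $\DD^d$ with
$$
I-S(w)^*S(z)=\sum_{k=1}^d(1-\overline{w}_kz_k)H_k(w)^*H_k(z).
$$
\item There is a unitary matrix $\left[\begin{smallmatrix}A&B\\ C&D\end{smallmatrix}\right]$, with $A$ acting on a Hilbert space $\cX_1\oplus\dots\oplus\cX_d$, so that $S(z)=D+CZ(I-AZ)^{-1}B$, where $Z=\bigoplus_k z_kI_{\cX_k}$.
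\end{enumerate}
\end{theorem}

Versions of this theorem hold for the class generated by an arbitrary collection of test functions; see Dritschel-McCullough \cite{DM} and, for the matrix-valued setting, Ball-Guerra Huam\'an \cite{BG}. Each of the three conditions quantifies over an infinite-dimensional object. As is pointed out in \cite{BG}, one is therefore left without an intrinsic description of the class, and that paper supplies such descriptions for two families of examples. Our question is whether a finite description can be expected in general.

For $d\le2$ the answer is yes. By the theorems of von Neumann and And\^o \cite{Ando}, $\SA_d$ is then the Schur class, so membership of a matrix polynomial with rational coefficients is decided by Tarski's algorithm \cite{Tarski}. For $d\ge3$ the two classes differ \cite{Var, CD}, and a recent preprint \cite{Triples} shows that the corresponding norms are not even equivalent. There are nevertheless finite criteria in important cases. Interpolation at finitely many points is a semidefinite program \cite{BT}. So is membership for a rational inner function, by the degree bounds of Knese \cite{Knese11}, and for a homogeneous polynomial, by Hartz-Wang \cite{HW}. In general it is enough to test on tuples of matrices \cite{Knese25, HW}, and one might hope that matrices of a size determined by the polynomial will do.

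Our main result is that there is no finite criterion, already for the three coordinate test functions. Write $\cP_n$ for the finite-dimensional space of $n\times n$ matrix polynomials in three variables of degree at most $n$.

\begin{theorem}\label{T:main}
There is an integer $n$ for which the following hold:
\begin{enumerate}
\item No algorithm decides, given $P\in\cP_n$ with rational coefficients and $\|P\|_\infty=1$, whether $P\in\SA_3$. More precisely, non-membership is a complete recursively enumerable problem.
\item The compact convex set $\cP_n\cap\SA_3$ is not definable in any o-minimal expansion of the real field.
\end{enumerate}
In particular, membership of matrix polynomials with rational coefficients in $\SA_d$ is decidable if and only if $d\le 2$.
\end{theorem}

Part (2) rules out a description of $\cP_n\cap\SA_3$ by finitely many polynomial inequalities, by a semidefinite program of any size, or by inequalities involving exponentials and restricted analytic functions (see \cite{vdD}). It also shows that, for every $k$, some $P\in\cP_n$ outside $\SA_3$ satisfies $\|P(T)\|\le1$ for all commuting triples of $k\times k$ contractions, since the latter condition is semialgebraic. At the cost of more variables we obtain the scalar-valued statement.

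\begin{corollary}\label{C:scalar}
For some fixed $d$ and some fixed degree, both parts of Theorem \ref{T:main} hold for scalar polynomials in $d$ variables. Consequently it is undecidable whether a member of a finite collection of polynomial test functions can be omitted without changing the associated Schur-Agler class.
\end{corollary}

Questions on the exact computation of operator norms were raised for group $C^*$-algebras by Fritz-Netzer-Thom \cite{FNT}, and Mehta-Slofstra-Zhao \cite{MSZ} proved that positivity is undecidable in tensor products of free $*$-algebras. Those problems concern noncommuting generators. In Theorem \ref{T:main} the algebra is the commutative polynomial ring in three variables, and the computation is carried out by the boundary values of an Agler decomposition.

The paper is organized as follows. Section \ref{S:prelim} fixes notation for hereditary forms and introduces a class of functional equations. Section \ref{S:main} associates with each such system a matrix polynomial on the tridisk whose Agler decompositions solve the system. Section \ref{S:ex} applies this to a system which encodes the halting problem, and then treats the scalar-valued case.

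\section{Preliminaries}\label{S:prelim}

\subsection{Hereditary forms}

By a {\em monomial} we mean $\theta z^\gamma$ with $|\theta|=1$ and $\gamma\in\ZZ_+^3$. When a commuting triple $T$ of contractions is understood, we write $ph$ for $p(T)h$. For a monomial $\mu$ we set
$$
\Delta_\mu(h,h')=\langle h,h'\rangle-\langle \mu h,\mu h'\rangle,\qquad \|h\|_\mu=\Delta_\mu(h,h)^{1/2}.
$$
Then $\Delta_\mu$ is a semi-inner product and
\begin{equation}\label{cocycle}
\Delta_{\mu\nu}(h,h')=\Delta_\mu(h,h')+\Delta_\nu(\mu h,\mu h').
\end{equation}
We shall constantly use that
\begin{equation}\label{monotone}
\|h\|_\mu\le\|h\|,\qquad \|\nu h\|_\mu\le\|h\|_{\mu'}\ \text{ if $\mu\nu$ divides $\mu'$.}
\end{equation}

A {\em hereditary form} in a column $y$ of vectors is a real-valued finite sum $r[y]=\sum_j\langle a_jy,b_jy\rangle$, where the $a_j,b_j$ are rows of polynomials. It is determined by its {\em kernel} $r(z,w)=\sum_jb_j(w)^*a_j(z)$. If this kernel is a positive multiple of $I-P(w)^*P(z)$, then $P\in\SA_3$ exactly when $r[y]\ge0$ for all $T$ and $y$.

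\subsection{Binomial systems}\label{S:systems}

A {\em binomial system} has finitely many unknown functions $f_a$ on $\TT$, each assigned an index $i(a)\in\{1,2\}$, and finitely many equations, indexed by $e$, of the form
\begin{equation}\label{system}
\sum_a v_{ea}(\zeta_1,\zeta_2)\,f_a(\zeta_{i(a)})=c_e\quad\text{for }\zeta\in\TT^2\text{ with }U_e(\zeta)=1.
\end{equation}
Here $U_e$ is a monomial in $z_1,z_2$ involving both variables, $c_e$ is a constant, and the $v_{ea}$ are polynomials. We require that for each $e$ there be an index $a(e)$ with $v_{e,a(e)}=1$.

We say that the system has {\em size at most $D$}, where $D\ge3$ is an integer, if $D$ bounds the numbers of unknowns and equations, the degrees of the $U_e$ and $v_{ea}$, and the moduli of the coefficients of the $v_{ea}$. A {\em bounded solution} consists of functions $f_a\in L^\infty(\TT)$ satisfying \eqref{system} almost everywhere on each curve. We also use the Banach algebra $\cW$ of functions on $\TT$ with finite norm
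$$
\|f\|_\cW=\sum_{n\in\ZZ}(1+|n|)^4|\widehat f(n)|.
$$

Any finite system of one-variable equations
\begin{equation}\label{Mahler}
\sum_l v_l(\zeta)f_{a_l}(\theta_l\zeta^{k_l})=c\qquad(\zeta\in\TT),
\end{equation}
with $|\theta_l|=1$, $k_l\ge1$, and polynomials $v_l$ one of which equals $1$, can be rewritten as a binomial system. Indeed, assign the index $1$ to the original unknowns. For each term introduce an unknown $g_l$ of index $2$ together with the equation $g_l(\zeta_2)-f_{a_l}(\zeta_1)=0$ on the curve $\overline{\theta}_l\zeta_1\zeta_2^{k_l}=1$. Then \eqref{Mahler} becomes $\sum_lv_l(\zeta_1)g_l(\zeta_2)=c$ on the curve $\zeta_1\zeta_2=1$. Note that $\|g_l\|_\cW\le k_l^4\|f_{a_l}\|_\cW$.

\section{The matrix polynomial associated with a binomial system}\label{S:main}

Suppose that we are given a binomial system of size at most $D$. Throughout this section $C$ denotes constants depending only on $D$. Set $N=5D$ and
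\begin{gather*}
V_a=z_{i(a)}z_3,\qquad q_{ea}=(1-U_e)(1-V_a),\qquad \beta=1-z_3^{N+1},\\
Q=(z_1z_2z_3)^{4D},\qquad M=(z_1z_2)^Dz_3^N,\qquad M'=(z_1z_2)^Nz_3.
\end{gather*}
We need a cycle of seven monomials $m_l$, with indices read modulo $7$, and the least common multiples $b_l$ of $m_l$ and $m_{l+1}$. Identifying $z^\gamma$ with $\gamma$, they are
$$
\begin{array}{c|c|c}
l&m_l&b_l\\ \hline
1&(3,0,1)&(3,1,1)\\
2&(2,1,1)&(2,1,N)\\
3&(1,1,N)&(1,2,N)\\
4&(1,2,1)&(1,3,1)\\
5&(0,3,1)&(0,N,1)\\
6&(0,N,0)&(N,N,0)\\
7&(N,0,0)&(N,0,1)
\end{array}
$$
We also put $m_*=z_1^3z_2^3z_3$, the least common multiple of $m_1$ and $m_5$.

The column $y$ has entries $\xi_1,\dots,\xi_7,\eta$, and one entry $x_{ea}$ for each pair $(e,a)$. Define
\begin{gather*}
\sigma_l=\frac{b_l}{m_l}\xi_l-\frac{b_l}{m_{l+1}}\xi_{l+1},\qquad
\sigma'=\beta\xi_1-z_1^3\eta,\qquad \sigma''=\beta\xi_5-z_2^3\eta,\\
\tau=z_2^3\xi_1-z_1^3\xi_5,\qquad cx=\sum_ec_ex_{e,a(e)},
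\end{gather*}
so that $c$ is regarded as a constant row. We introduce two nonnegative forms
\begin{align*}
\bA={}&\sum_{l=1}^7\left(\|\xi_l\|^2_{b_l/m_l}+\|\xi_{l+1}\|^2_{b_l/m_{l+1}}\right)
+\|\xi_1\|^2_{z_3^{N+1}}+\|\xi_5\|^2_{z_3^{N+1}}\\
&+\|\eta\|^2_{z_1^3}+\|\eta\|^2_{z_2^3}+\sum_{e,a}\ \sum_{z^\gamma\mid Q}\|x_{ea}\|^2_{z^\gamma},\\
\bB={}&\sum_{l=1}^7\|\sigma_l\|^2+\|\sigma'\|^2+\|\sigma''\|^2+\sum_{e,a}\|q_{ea}x_{ea}\|^2\\
&+\sum_{e,a}\|x_{ea}-v_{ea}x_{e,a(e)}\|_M^2+\sum_a\Big\|\sum_ex_{ea}\Big\|^2_{M'}
\end{align*}
and the linear functional
\begin{align*}
\Lambda(h)&=\Delta_{z_2^3}(m_1h,\xi_1)-\Delta_{z_1^3}(m_5h,\xi_5)\\
&=\langle m_1h,\xi_1\rangle-\langle m_5h,\xi_5\rangle-\langle m_*h,\tau\rangle .
\end{align*}
The form associated with the system is
\begin{equation}\label{defr}
r=\bA+\epsilon\bB-\epsilon^2\|\tau\|^2+2\operatorname{Re}\Lambda(cx).
\end{equation}
We have $\tau=\beta\tau+z_3^{N+1}\tau$, where
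$$
\beta\tau=z_2^3\sigma'-z_1^3\sigma'',\qquad
z_3^{N-1}\tau=\sum_{l=1}^4\frac{z_1^3z_2^3z_3^N}{b_l}\,\sigma_l .
$$
Hence, for $0<\epsilon\le1/12$,
\begin{equation}\label{lower}
\|\tau\|^2\le6\bB,\qquad r\ge\frac\epsilon2(\bA+\bB)-2|\Lambda(cx)|.
\end{equation}

The main result of this section is the following.

\begin{theorem}\label{T:system}
For each $D$ there are positive rational numbers $\epsilon,\kappa$ with the following property. Given a binomial system of size at most $D$ with all $|c_e|\le\kappa$, there is a matrix polynomial $P$, with dimensions and degree bounded in terms of $D$, such that
\begin{equation}\label{defP}
I-P(w)^*P(z)=\epsilon\, r(z,w).
\end{equation}
If the data lie in $\QQ(i)$, such a $P$ with coefficients in $\QQ(i)$ can be computed from them. Any $P$ satisfying \eqref{defP} has $\|P\|_\infty=1$. Consider the following conditions:
\begin{enumerate}
\item The system has a solution with $\|f_a\|_\cW\le\kappa$ for all $a$.
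\item $P\in\SA_3$.
\item The system has a bounded solution.
\end{enumerate}
Then (1) $\Rightarrow$ (2) $\Rightarrow$ (3).
\end{theorem}

We first construct $P$, and then prove the two implications.

\begin{proof}[Construction of $P$]
We compare forms as kernels, that is, through their Hermitian coefficient matrices. List the entries $y_j$ of $y$, together with all $\mu y_j$ for which $\|y_j\|^2_\mu$ occurs in $\bA$. Let $\mathbf S$ be the sum of the squared norms of the members of this list. For small $\epsilon$ we have $\|y\|^2-\epsilon\bA\succeq\epsilon\mathbf S$.

Each vector whose norm or seminorm occurs in $\bB$ is a linear combination of members of the list, so $\bB\preceq C\mathbf S$. The vectors $m_1cx$, $m_5cx$, $m_*cx$ are also such combinations, and
$$
\epsilon^3\|\tau\|^2+2\epsilon\operatorname{Re}\langle m_*cx,\tau\rangle\succeq-\epsilon^{-1}\|m_*cx\|^2 .
$$
Thus, if $\kappa\le\epsilon^2$, then $\|y\|^2-\epsilon r\succeq(\epsilon-C\epsilon^2)\mathbf S$. We fix a rational $\epsilon\le1/12$ so small that the right side is a positive kernel. Factoring the coefficient matrix of $\|y\|^2-\epsilon r$ gives $P$. A positive semidefinite $p\times p$ matrix over $\QQ(i)$ can be factored effectively as $G^*G$ with $G$ a $2p\times p$ matrix over $\QQ(i)$, by Gaussian elimination and the four-square theorem.

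If $T$ is a point of the closed tridisk, then $\|\xi_1\|^2_{z_2^3}\le3\|\xi_1\|^2_{z_2}\le3\bA$, and likewise $\|\xi_5\|^2_{z_1^3}\le3\bA$. Hence $|\Lambda(cx)|\le C\kappa\bA$ at such points, and \eqref{lower} gives $\|P\|_\infty\le1$ once $\kappa$ is small. Equality holds since $r$ vanishes at $z\in\TT^3$ on the vector
\begin{equation}\label{tight}
\xi_l=m_l(z),\qquad\eta=z_3\beta(z),\qquad x=0,
\end{equation}
for which $\sigma_l$, $\sigma'$, $\sigma''$, $\tau$ are identically zero.
\end{proof}

\begin{proof}[Proof of (1) $\Rightarrow$ (2)]
Fix commuting contractions $T$ and a column $y$ with $\bA+\bB\le1$. By homogeneity and \eqref{lower}, it suffices to show that
\begin{equation}\label{goal}
|\Lambda(cx)|\le C\kappa,
\end{equation}
and then to take $\kappa$ small.

\smallskip
\textbf{Step 1: Reduction to a splitting of $cx$.}

\begin{lemma}\label{L:twoways}
For every vector $h$ we have both $|\Lambda(h)|\le C\|h\|_M$ and $|\Lambda(h)|\le C\|h\|_{M'}$.
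\end{lemma}

\begin{proof}[Proof of Lemma]
Let $L$ be $M$ or $M'$, and put $\Lambda_l=\Delta_{L/m_l}(m_lh,\xi_l)$ whenever $m_l$ divides $L$. If $b_l$ divides $L$, then \eqref{cocycle} gives
$$
\Lambda_l-\Lambda_{l+1}=\Delta_{b_l/m_l}(m_lh,\xi_l)-\Delta_{b_l/m_{l+1}}(m_{l+1}h,\xi_{l+1})+\Delta_{L/b_l}(b_lh,\sigma_l).
$$
By \eqref{monotone} this has modulus at most $3\|h\|_L$. Now $b_1,\dots,b_4$ divide $M$, while $b_5,b_6,b_7$ divide $M'$. Going around the cycle one way or the other, we get $|\Lambda_1-\Lambda_5|\le12\|h\|_L$. Finally $\Lambda_1-\Lambda_5=\Lambda(h)+\Delta_{L/m_*}(m_*h,\tau)$ and $\|\tau\|^2\le6$.
\end{proof}

Thus \eqref{goal} follows once we find a vector $h$ with
\begin{equation}\label{split}
\|h\|_{M'}\le C\kappa,\qquad\|h-cx\|_M\le C\kappa .
\end{equation}
We shall take $h=\sum_{e,a}f_a(z_{i(a)})x_{ea}$, after giving a meaning to negative powers.

\smallskip
\textbf{Step 2: Negative powers.}
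Fix $s=(e,a)$ and put $i=i(a)$. For $n\ge0$, the polynomial
$$
\chi_n=U_e^n+V_a^n-U_e^nV_a^n=1-(1-U_e^n)(1-V_a^n)
$$
is divisible by $z_i^n$. Since $\|q_sx_s\|\le1$, we have $\|(1-\chi_n)x_s\|\le n^2$. If $\lambda$ is a Laurent monomial whose only negative exponent is the exponent $-n$ of $z_i$, we define $\lambda x_s=(\lambda\chi_n)x_s$. As $\|\lambda x_s\|\le3\|x_s\|$, this extends linearly to absolutely convergent series.

If $\lambda\chi_n$ and $\lambda\chi_{n'}$ are both polynomials, then comparing each with $\lambda\chi_n\chi_{n'}$ shows that
\begin{equation}\label{assoc}
\|(\lambda\chi_n)x_s-(\lambda\chi_{n'})x_s\|\le3(n^2+n'^2).
\end{equation}
In particular $\|\mu(\lambda x_s)-(\mu\lambda)x_s\|\le6n^2$ for every monomial $\mu$.

In the next two lemmas $W$ is one of the monomials $U_e$ or $V_a$. We write $M_W=M$ in the first case and $M_W=M'$ in the second, so that $W$ divides $M_W$. Given $s=(e,a)$, we let $u_s$ denote the variable other than $z_{i(a)}$ which occurs in $W$.

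\begin{lemma}\label{L:small}
For $n\in\ZZ$ and $0\le p\le2D$,
$$
\big\|\big(z_i^nu_s^p(1-W)\big)x_s\big\|_{M_W}\le C(1+|n|)^2 .
$$
\end{lemma}

\begin{proof}[Proof of Lemma]
Let $W'$ be the other one of $U_e,V_a$. It involves precisely the two variables different from $u=u_s$. Put $g=(1-W)x_s$. Since $u^{3D}WW'$ divides $Q$, we have $\|g\|_{u^{3D}W'}\le2$. Also $\|(1-W')g\|\le1$, so $\|W'^{\,l}g\|_{u^{3D}W'}\le2+l$. Summing by means of \eqref{cocycle} gives
$$
\|g\|_{u^{3D}W'^{\,m}}\le Cm^2\qquad(m\ge1).
$$
The genuine monomial $\mu=z_i^nW'^{\,|n|}u^p$ has the property that $\mu M_W$ divides $u^{3D}W'^{\,2|n|+N}$. Hence $\|\mu g\|_{M_W}\le C(1+|n|)^2$. By \eqref{assoc}, the vector in the statement is within $Cn^2$ of $(z_i^nu^p\chi_{|n|})g$. Both this vector and $\mu g$ are within $Cn^2$ of $\mu\chi_{|n|}g$, and the lemma follows.
\end{proof}

\textbf{Step 3: Multiplication along a curve.}
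Let $k=\sum_sR_sx_s$ be either $x_{ea}-v_{ea}x_{e,a(e)}$ (with $a\ne a(e)$ and $W=U_e$) or $\sum_ex_{ea}$ (with $W=V_a$). In both cases $\|k\|_{M_W}\le1$. Let $\nu$ be a monomial in the two variables of $W$. For each $s$ occurring in $k$ put $\nu_s=\nu/W^p$, where $p$ is the largest integer which leaves the exponent of $u_s$ nonnegative. Define
$$
k_\nu=\sum_s(R_s\nu_s)x_s .
$$

\begin{lemma}\label{L:shift}
$\|k_\nu\|_{M_W}\le C(1+\deg\nu)^4$.
\end{lemma}

\begin{proof}[Proof of Lemma]
Let $u$ be one of the variables of $W$. For each $s$, either $(u\nu)_s=u\nu_s$ or $(u\nu)_s-u\nu_s=(u\nu)_s(1-W)$. By Lemma \ref{L:small} and \eqref{assoc}, there is therefore a bound $\delta_\nu=C(1+\deg\nu)^2$ such that
$$
\|k_{u\nu}-uk_\nu\|_{M_W}\le\delta_\nu,\qquad\|(1-W)k_\nu\|_{M_W}\le\delta_\nu .
$$
Put $g_\nu=(M_W/W)k_\nu$. By \eqref{monotone},
$$
\|g_{u\nu}-ug_\nu\|_W\le\delta_\nu,\qquad \|Wg_\nu\|_u\le\|g_\nu\|_u+\delta_\nu,\qquad\|g_\nu\|_u\le\|g_\nu\|_W .
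$$
Expanding $\|g_\nu\|^2_{uW}$ in two ways by \eqref{cocycle} gives
$$
\|ug_\nu\|_W^2=\|g_\nu\|_W^2+\|Wg_\nu\|_u^2-\|g_\nu\|_u^2\le(\|g_\nu\|_W+\delta_\nu)^2 .
$$
Thus $\|g_{u\nu}\|_W\le\|g_\nu\|_W+2\delta_\nu$. Since $\|g_1\|_W\le1$, we obtain $\|g_\nu\|_W\le C(1+\deg\nu)^3$. Finally
$$
\|uk_\nu\|^2_{M_W}\le\|k_\nu\|^2_{uM_W}=\|k_\nu\|^2_{M_W}+\|Wg_\nu\|_u^2 ,
$$
so that $\|k_{u\nu}\|_{M_W}\le\|k_\nu\|_{M_W}+\|g_\nu\|_W+2\delta_\nu$. A second summation proves the lemma.
\end{proof}

\textbf{Step 4: Verification of \eqref{split}.}
Apply Lemma \ref{L:shift} with $\nu=z_{i(a)}^nW^{|n|}$, multiply by $\widehat f_a(n)$, and sum over $n\in\ZZ$. For $W=V_a$ we have $k_\nu=\sum_ez_{i(a)}^nx_{ea}$, and summing over $a$ gives $\|h\|_{M'}\le C\kappa$.

For $W=U_e$, put $s=(e,a(e))$ and $i=i(a(e))$, and sum over $a\ne a(e)$. We get
$$
\Big\|\sum_{a\ne a(e)}f_a(z_{i(a)})x_{ea}+\psi x_s\Big\|_M\le C\kappa .
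$$
Here $\psi$ is a polynomial in $u_s$ of degree at most $2D$ whose coefficients are functions of $z_i$ with $\cW$-norm at most $C\kappa$. On the curve $U_e=1$ it equals $-\sum_{a\ne a(e)}v_{ea}f_a$, which is $f_{a(e)}-c_e$ by \eqref{system}.

Divide $f_{a(e)}-c_e-\psi$ by $1-U_e$ as a polynomial in $u_s$; the leading coefficient of the divisor is a unit of $\cW$. For each $z_i\in\TT$ the roots of the divisor are simple and lie on $\TT$, so the remainder is zero. The quotient has coefficients of $\cW$-norm at most $C\kappa$, and Lemma \ref{L:small} gives $\|(f_{a(e)}-c_e-\psi)x_s\|_M\le C\kappa$. Adding the last two estimates and summing over $e$ yields $\|h-cx\|_M\le C\kappa$.
\end{proof}

\begin{proof}[Proof of (2) $\Rightarrow$ (3)]
Write $t_k=\overline w_kz_k$. By Theorem \ref{T:Agler},
\begin{equation}\label{AD}
r(z,w)=\sum_{k=1}^3(1-t_k)H_k(w)^*H_k(z).
\end{equation}
Let $h_k(z)=\sum_\gamma h_{k,\gamma}z^\gamma$ be the result of applying $H_k(z)$ to the vector \eqref{tight}, and let $G_k(z)$ be the restriction of $H_k(z)$ to the $x$-coordinates. We regard the index $(k,\gamma)$ as the edge of the lattice $\ZZ_+^3$ which leaves $\gamma$ in the $k$th direction.

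\smallskip
\textbf{Step 1: The support of the $h_k$.}
Consider four paths from $m_1$ to $m_5$, each made of segments parallel to the axes, with the following successive {\em corners}:
\begin{align*}
\Gamma_1&\colon\ m_1,\ b_7,\ m_7,\ b_6,\ m_6,\ b_5,\ m_5,\\
\Gamma_2&\colon\ m_1,\ b_1,\ m_2,\ b_2,\ m_3,\ b_3,\ m_4,\ b_4,\ m_5,\\
\Gamma_3&\colon\ m_1,\ (3,0,N+2),\ (0,0,N+2),\ (0,3,N+2),\ m_5,\\
\Gamma_4&\colon\ m_1,\ (0,0,1),\ m_5 .
\end{align*}
They meet only at their endpoints.

\begin{lemma}\label{L:support}
We have $h_{k,\gamma}=0$ unless the edge $(k,\gamma)$ lies on one of these paths. Moreover $h_{1,(0,0,N+2)}=-h_{1,(0,0,1)}$.
\end{lemma}

\begin{proof}[Proof of Lemma]
Applying \eqref{AD} to \eqref{tight} on both sides gives
\begin{align}
\sum_k(1-t_k)h_k(w)^*h_k(z)={}&2\sum_l(t^{m_l}-t^{b_l})+(t^{m_1}+t^{m_5})(1-t_3^{N+1})\notag\\
&+t_3\overline{\beta(w)}\beta(z)\,(2-t_1^3-t_2^3).\label{starAD}
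\end{align}
Compare the coefficients of $t^\gamma$. The numbers $\|h_{k,\gamma}\|^2$ form a nonnegative flow on the lattice which is conserved except at the corners and has total divergence zero. Hence no flow leaves $\{|\gamma|\le R\}$ for large $R$, and the flow has finite support. Following it backward and forward, we see that every edge carrying flow lies on an increasing path between two corners.

Let $F=\{(0,0),(1,0),(2,0),(0,1),(0,2)\}$. For $\pi\in F$ let $h_{k,\pi}(z_3)$ be the coefficient of $z_1^{\pi_1}z_2^{\pi_2}$ in $h_k$. By the preceding paragraph it is a polynomial of degree at most $N+2$ which vanishes at $0$. Put $K_{k,\pi}=h_{k,\pi}(w_3)^*h_{k,\pi}(z_3)$. The coefficient of $t_1^{\pi_1}t_2^{\pi_2}$ in \eqref{starAD} gives
$$
K_{1,\pi}+K_{2,\pi}+(1-t_3)K_{3,\pi}=
\begin{cases}2t_3\overline{\beta(w)}\beta(z),&\pi=(0,0),\\ K_{1,(p-1,0)},&\pi=(p,0),\ p>0,\\ K_{2,(0,p-1)},&\pi=(0,p),\ p>0.\end{cases}
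$$
Assume inductively that the right side is a constant multiple of $t_3\overline{\beta(w)}\beta(z)$. Taking $z_3=w_3$ to be an $(N+1)$st root of unity, we see that $h_{1,\pi}$ and $h_{2,\pi}$ vanish there. Hence each is a constant vector times $z_3\beta$. Then $(1-t_3)K_{3,\pi}$ is a constant multiple of $t_3\overline{\beta(w)}\beta(z)$, which forces $K_{3,\pi}=0$. This completes the induction and proves the last assertion of the lemma.

A horizontal edge at height $N+2$ which carries flow must lead to $(3,0,N+2)$ or $(0,3,N+2)$. It follows that the edges which start over $F$ and carry flow all lie on $\Gamma_3$ or $\Gamma_4$. In particular, flow leaves the region over $F$ only by entering a corner. Every other edge carrying flow therefore lies between two corners different from $(0,0,1)$ and $(0,0,N+2)$. By inspection of the table, two such corners are comparable only if they are consecutive on one of the paths.
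\end{proof}

\textbf{Step 2: A holomorphic flow.}
Put $g_{k,\gamma}(z)=h_{k,\gamma}^*G_k(z)$. This is a holomorphic row with entries indexed by the pairs $(e,a)$. Apply \eqref{AD} to \eqref{tight} on the $w$-side and to the $x$-coordinates on the $z$-side:
$$
\sum_{k,\gamma}(1-t_k)\,t^\gamma\,z^{-\gamma}g_{k,\gamma}(z)=(t^{m_1}-t^{m_5})\,c .
$$
For fixed $z$ with nonzero coordinates, this says that $z^{-\gamma}g_{k,\gamma}(z)$ is a row-valued flow of strength $c$ from $m_1$ to $m_5$. By Lemma \ref{L:support} it has a constant value $\Phi_j(z)$ along each oriented path $\Gamma_j$, and $\Phi_4=-z_3^{N+1}\Phi_3$. Writing $\Phi=\Phi_1$, we get
\begin{equation}\label{balance}
\Phi+\Phi_2+\beta\Phi_3=c .
\end{equation}
Since $m_6\Phi$ and $m_7\Phi$ are holomorphic, so is $\Phi$. Since $m_1\Phi_3$ and $m_5\Phi_3$ are holomorphic, so is $z_3\Phi_3$. From the last edges of the long segments we read off that
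\begin{equation}\label{tops}
z_1^{N-1}z_3\Phi,\qquad z_2^{N-1}z_3\Phi,\qquad z_1^2z_2z_3^{N-1}\Phi_2,\qquad z_1^3z_3^{N+1}\Phi_3
\end{equation}
have the form $\pm g_{k,\gamma}$ with $k=1,2,3,3$ respectively.

\smallskip
\textbf{Step 3: Degree bounds along boundary disks.}
Let $W$ be one of the $U_e$ or $V_a$. Let $z_k$ be the variable absent from $W$, and let $z'\in\DD^2$ denote the other two. Let $\cI(W)$ be the space of functions $(1-W)G$, where $G$ is holomorphic on $\DD^3$ and $\sup_{z'}\|G(z',\cdot)\|_{H^2}<\infty$. This space is closed under multiplication by polynomials and under truncation of the Taylor series in $z_k$. It is also closed under division by a monomial whenever the quotient is holomorphic. Each $J\in\cI(W)$ satisfies
\begin{equation}\label{vanish}
|J(\rho\zeta',z_k)|=O\big((1-\rho)^{1/2}\big)\quad\text{as }\rho\uparrow1,
\end{equation}
uniformly for $\zeta'\in\TT^2$ with $W(\zeta')=1$ and $|z_k|\le\rho$. We write $\be_{ea}$ for the standard basis vectors of the $x$-coordinates.

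\begin{lemma}\label{L:leaf}
Let $(W,v,p)$ be one of
$$
(U_e,\be_{ea},N),\quad \Big(U_e,\sum_av_{ea}\be_{ea},N-1\Big),\quad(V_a,\be_{ea},N),\quad(V_a,\be_{ea}-\be_{e'a},N-1).
$$
Then, for every $\gamma$, the function $g_{k,\gamma}v$ has bounded $H^2$-norm in $z_k$, and its part of degree at least $p$ in $z_k$ belongs to $\cI(W)$.
\end{lemma}

\begin{proof}[Proof of Lemma]
Fix $z'=w'$, so that $v$ is a constant vector. The $x$-block of $r$ is a positive combination of the kernels of the terms $\|q_{ea}x_{ea}\|^2$ and of terms $\|Rx\|^2_\mu$. Each $q_{ea}$ which acts on a nonzero entry of $v$ is divisible by $1-W$. For $\mu=\mu'(z')z_k^j$ we write
$$
1-\overline{\mu(w)}\mu(z)=(1-|\mu'|^2)+|\mu'|^2(1-t_k^j).
$$
In this way we obtain
$$
v^*rv=(1-t_k)K^0+K^1,
$$
where $K^0,K^1$ are positive polynomial kernels in $(z_k,w_k)$ of bounded degree. The coefficients of $K^0$ are bounded, and those of $K^1$ are at most $C\vartheta$ in modulus, where $\vartheta=|1-W|^2+2-\|z'\|_2^2$.

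We claim that $K^0$ has degree less than $p$ in $z_k$. Terms with $\mu\ne M_W$ contribute degree less than $4D\le N-1$. For terms with $\mu=M_W$, the function $Rv$ is independent of $z_k$, so they contribute degree at most $N-1$. In the two cases where $p=N-1$ we have $Rv=0$ for all of these terms. This proves the claim.

By \eqref{AD},
$$
v^*G_k(w)^*G_k(z)v\preceq K^0+\frac{K^1}{1-t_k}\preceq K^0+\frac{C\vartheta}{1-t_k}.
$$
Hence $g_{k,\gamma}v$ is bounded in $H^2$, and its part $J$ of degree at least $p$ satisfies $\|J(z',\cdot)\|^2_{H^2}\le C'\vartheta$, with $C'$ independent of $z'$. For $\alpha>0$, the $H^2$-valued holomorphic function $J/(1+\alpha-W)$ has squared norm at most $C'+o(1)$ on $\rho\TT^2$ as $\rho\uparrow1$. By the maximum principle its squared norm is at most $C'$ on $\DD^2$. Letting $\alpha\downarrow0$ gives $J\in\cI(W)$.
\end{proof}

\textbf{Step 4: Construction of the solution.}
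Let $j(a)=3-i(a)$, so that $z_{j(a)}$ is the variable absent from $V_a$. Lemma \ref{L:leaf}, applied to the first two functions in \eqref{tops}, shows that $\Phi_{ea}|_{z_{j(a)}=0}$ is bounded and that
\begin{equation}\label{relV}
\Phi_{ea}-\Phi_{ea}|_{z_{j(a)}=0}\in\cI(V_a),\qquad\Phi_{ea}-\Phi_{e'a}\in\cI(V_a).
\end{equation}
The last function in \eqref{tops} is divisible by $z_3^N$, so the lemma shows that the $(e,a)$-entry of $z_3\Phi_3$ lies in $\cI(U_e)$. By \eqref{balance}, the $(e,a)$-entries of $z_3^{N-1}\Phi_2$ and $z_3^{N-1}(c-\Phi)$ then agree modulo $\cI(U_e)$. Applying the lemma to the third function in \eqref{tops} now gives
\begin{equation}\label{relU}
\Phi_{ea}-\Phi_{ea}|_{z_3=0}\in\cI(U_e),\qquad\sum_av_{ea}\Phi_{ea}-c_e\in\cI(U_e).
\end{equation}

Fix an equation $e_0$. For $\zeta\in\TT$ let $f^\rho_a(\zeta)$ be the value of $\Phi_{e_0a}$ at the point with $z_{i(a)}=\rho\zeta$, $z_{j(a)}=0$, $z_3=\rho\overline\zeta$. These functions are bounded uniformly in $\rho$. By \eqref{vanish}, \eqref{relV} and \eqref{relU}, uniformly on the curve $U_e(\zeta_1,\zeta_2)=1$,
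$$
\Phi_{ea}(\rho\zeta_1,\rho\zeta_2,0)=\Phi_{ea}(\rho\zeta_1,\rho\zeta_2,\rho\overline\zeta_{i(a)})+o(1)=f_a^\rho(\zeta_{i(a)})+o(1).
$$
By the second relation in \eqref{relU}, the $f_a^\rho$ therefore satisfy \eqref{system} up to a uniform error $o(1)$. Each coordinate maps each curve onto $\TT$ as a finite covering, so composition with it is weak-$*$ continuous on $L^\infty$. Any weak-$*$ limit point of $(f^\rho_a)_a$ is thus a bounded solution.
\end{proof}

\begin{remark}\label{R:history}
The path $\Gamma_1$ makes the entries of $\Phi$ behave on the boundary as functions of one variable, and $\Gamma_2$ imposes the equations. The paths $\Gamma_3,\Gamma_4$ carry nothing on the relevant part of the boundary. They come from the vector $\eta$, whose role is to give the bound on $\tau$ in \eqref{lower}.

Cycles as obstructions to dilation are familiar from Parrott's example \cite{Parrott} and its versions for digraph algebras (see \cite{Davidson}). Degree bounds for Agler decompositions of rational inner functions are due to Knese \cite{Knese11}. Lemma \ref{L:leaf} is an analogue for a function which is isometric only on certain vectors over certain subtori.
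\end{remark}

\section{Undecidable problems arising from binomial systems}\label{S:ex}

\subsection{Matrix polynomials over the tridisk}

We use Conway's theorem on generalized Collatz maps. It is obtained by storing the registers of a universal register machine as exponents of primes.

\begin{theorem}\label{T:Conway} (See \cite{Conway72, Conway87}.)
There are an integer $m\ge1$, a set $R\subset\{0,\dots,m-1\}$, and integers $p_j\ge0$, $q_j\ge1$ ($j\in R$) with the following property. Define a partial map on $\ZZ$ by
$$
G(j+mk)=p_j+q_jk\qquad(j\in R,\ k\in\ZZ),
$$
and say that $\nu$ {\em halts} if some iterate $G^l(\nu)$, $l\ge0$, lies outside the domain of $G$. Then the set of halting integers $\nu\ge1$ is a complete recursively enumerable set.
\end{theorem}

The translation of Collatz-type iterations into functional equations for generating functions goes back to Berg-Meinardus \cite{BM}. We use a version in which the starting point enters only through a coefficient.

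Choose $L\ge1$ with $1+G(k)\le L(1+k)$ for all $k\ge0$ in the domain of $G$, and a rational $\delta>0$ with $\delta m<1$ and $\delta L^4\le1/2$. Let $\omega=(3+4i)/5$; this is unimodular and not a root of unity. For $t\in\TT$ and $c\ne0$, consider the following equations for functions $f$, $g$, $\varphi_j$ ($j\in R$):
\begin{align}
f(\omega\zeta)-tf(\zeta)&=0,\label{E1}\\
f(\zeta)-(1-\zeta)g(\zeta)&=c,\label{E2}\\
f(\zeta)-\sum_{j\in R}\left(\zeta^j\varphi_j(\zeta^m)-\delta\zeta^{p_j}\varphi_j(\zeta^{q_j})\right)&=0.\label{E3}
\end{align}
By Section \ref{S:systems} they form a binomial system $\Sigma(t,c)$ whose size is bounded independently of $t$ and $c$.

\begin{lemma}\label{L:machine}
\begin{enumerate}
\item If $\Sigma(t,c)$ has a bounded solution, then $t=\omega^\nu$ for an integer $\nu$ which does not halt.
\item If $\nu\ge1$ does not halt, then $\Sigma(\omega^\nu,c)$ has a solution whose $\cW$-norms are at most $C_0|c|\nu^5$, where $C_0\ge1$ is an integer independent of $\nu$ and $c$.
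\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{E2}, $f\ne0$. Then \eqref{E1} forces $t=\omega^\nu$ and $f=c'\zeta^\nu$ for some $\nu\in\ZZ$. Since $g$ is bounded, $c'=c$. Put $\varphi(\zeta)=\sum_{j\in R}\zeta^j\varphi_j(\zeta^m)$. Its Fourier coefficients are bounded and vanish outside the domain of $G$. Equation \eqref{E3} reads
$$
\widehat\varphi(k)=c\,\mathbf 1_{k=\nu}+\delta\sum_{G(k')=k}\widehat\varphi(k').
$$
Each $k$ has at most $m$ preimages and $\delta m<1$, so this recursion has a unique bounded solution. Therefore
\begin{equation}\label{orbit}
\varphi=c\sum_l\delta^l\zeta^{G^l(\nu)},
\end{equation}
the sum being over all $l$ for which $G^l(\nu)$ is defined. If $\nu$ halted, the last term would be a nonzero coefficient outside the domain of $G$.

(2) Take $f=c\zeta^\nu$ and $g=-c(1+\zeta+\dots+\zeta^{\nu-1})$, and obtain the $\varphi_j$ by splitting \eqref{orbit} into residue classes modulo $m$. Then $\|\varphi_j\|_\cW\le\|\varphi\|_\cW\le2|c|(1+\nu)^4$, and the bound follows.
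\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $\epsilon,\kappa$ be as in Theorem \ref{T:system}. Given $\nu\ge1$, compute the polynomial $P_\nu$ associated with $\Sigma(\omega^\nu,\kappa/(C_0\nu^5))$. Its dimensions and degree are bounded independently of $\nu$, and $\|P_\nu\|_\infty=1$. By Theorem \ref{T:system} and Lemma \ref{L:machine},
$$
P_\nu\in\SA_3\iff\nu\text{ does not halt.}
$$
Write $P_\nu=P'+iP''$, where $P',P''$ have rational coefficients. The polynomial $\left[\begin{smallmatrix}P'&-P''\\P''&P'\end{smallmatrix}\right]$ is unitarily equivalent to $(P'+iP'')\oplus(P'-iP'')$, and conjugating coefficients preserves both $\SA_3$ and the supremum norm. So we may use this rational polynomial in place of $P_\nu$. After adding zero rows and columns, all these polynomials lie in a single space $\cP_n$. This reduces the halting problem to non-membership.

Conversely, non-membership is recursively enumerable. Indeed, $P\in\SA_3$ if and only if $P$ has an Agler decomposition on every finite subset of $\DD^3$ (see the proof of \cite[Theorem 3.1]{BG}). For subsets of a given cardinality this is a first-order statement over the reals, and hence is decidable by \cite{Tarski}. This proves (1).

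For (2), let $X$ be the set of $t\in\TT$ for which there exist $c$ with $0<|c|\le\kappa$ and $P\in\SA_3$, of the dimensions and degree given by Theorem \ref{T:system}, satisfying \eqref{defP} for $\Sigma(t,c)$. Relation \eqref{defP} is semialgebraic in $(t,c,P)$. So if $\cP_n\cap\SA_3$ were definable in an o-minimal structure, $X$ would be definable as well. By Lemma \ref{L:machine}, $X$ is contained in $\{\omega^\nu\colon\nu\in\ZZ\}$ and contains $\omega^\nu$ for each of the infinitely many $\nu\ge1$ which do not halt. But a definable subset of the circle is a finite union of points and arcs, and cannot be countably infinite.

Finally, a polynomial in $z_1,z_2,z_3$ lies in $\SA_d$ for $d\ge3$ exactly when it lies in $\SA_3$, and the case $d\le2$ was noted in Section \ref{S:Intro}.
\end{proof}

\subsection{Scalar-valued polynomials}

The passage to scalar-valued functions rests on an exact reduction. Given an $n\times n$ matrix polynomial $P$ in $d$ variables, set
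$$
\widetilde P=\frac12\begin{bmatrix}P+I&P-I\\P-I&P+I\end{bmatrix},\qquad
p(z,\zeta,\eta)=\frac1{2n}\sum_{a,b=1}^{2n}\eta_a\widetilde P_{ab}(z)\zeta_b .
$$

\begin{theorem}\label{T:scalar}
$P\in\SA_d$ if and only if $p\in\SA_{d+4n}$.
\end{theorem}

\begin{proof}
The function $\widetilde P$ is unitarily equivalent to $P\oplus I$. The row $(\eta_a)/\sqrt{2n}$ and the column $(\zeta_b)/\sqrt{2n}$ are in the Schur-Agler class. This gives the forward implication.

Conversely, take a realization of $p$ and eliminate the states belonging to the variables $z$. We obtain
$$
p=D(z)+C(z)Z(I-A(z)Z)^{-1}B(z),\qquad Z=\sum_b\zeta_b\Pi_b+\sum_a\eta_a\Pi'_a .
$$
Here the $\Pi_b,\Pi'_a$ are mutually orthogonal projections, and $\left[\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right]$ is an operator-valued Schur-Agler function of $z$. The coefficient of $\eta_a\zeta_b$ in $p$ is $C\Pi_a'A\Pi_bB+C\Pi_bA\Pi'_aB$. Take transposes with respect to an orthonormal basis adapted to the projections. Then
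$$
\frac1{2n}\widetilde P=Y(A\oplus A^t)X,
$$
where $X$ has the mutually orthogonal columns $X_b=\Pi_bB\oplus(C\Pi_b)^t$, and $Y$ has the mutually orthogonal rows $Y_a=\begin{bmatrix}C\Pi'_a&(\Pi'_aB)^t\end{bmatrix}$.

The vectors $u_k=\be_k-\be_{n+k}$ ($1\le k\le n$) are fixed by $\widetilde P$ and $\widetilde P^*$. Hence at every $z\in\DD^d$,
$$
1=\sum_k\langle(A\oplus A^t)Xu_k,Y^*u_k\rangle\le\frac12\sum_k\left(\|Xu_k\|^2+\|Y^*u_k\|^2\right)=\frac{\|B\|^2+\|C\|^2}2\le1 .
$$
Thus $\|B\|=\|C\|=1$ throughout $\DD^d$. By the maximum principle $B$ and $C$ are constant, and so are $X$ and $Y$. Equality also gives $(A\oplus A^t)Xu_k=Y^*u_k$ and $(A\oplus A^t)^*Y^*u_k=Xu_k$. Therefore $YY^*u_k=X^*Xu_k=u_k/(2n)$. As $YY^*$ and $X^*X$ are diagonal, both equal $I/(2n)$. So $\widetilde P$ is obtained from $A\oplus A^t$ by multiplying by constant contractions. Transposing a realization shows that $A^t$ is in the Schur-Agler class along with $A$, and hence $P\in\SA_d$.
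\end{proof}

\begin{proof}[Proof of Corollary \ref{C:scalar}]
The map $P\mapsto p$ is affine, preserves rationality of coefficients, and raises the degree by two. If $\|P\|_\infty\le1$ then $\|p\|_\infty=1$, the value $1$ being attained at $\zeta=\eta=\sum_ku_k$. The first assertion therefore follows from Theorems \ref{T:main} and \ref{T:scalar}, with $d=3+4n$. For the second, adjoining $p$ to the $d$ coordinate functions leaves the associated Schur-Agler class unchanged exactly when $p\in\SA_d$.
\end{proof}

\begin{remark}
These results concern the exact inequality $\|P(T)\|\le1$, and place no obstacle in the way of approximating the Schur-Agler norm. The integer $n$ depends on a universal machine, and we have not tried to make it small. We do not know whether Corollary \ref{C:scalar} holds with $d=3$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Agler} J.~Agler, On the representation of certain holomorphic functions defined on a polydisc, in: {\em Topics in Operator Theory: Ernst D.~Hellinger Memorial Volume}, Oper. Theory Adv. Appl. 48, Birkh\"auser, 1990, 47--66.

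\bibitem{Ando} T.~And\^o, On a pair of commutative contractions, {\em Acta Sci. Math. (Szeged)} 24 (1963), 88--90.

\bibitem{BG} J.A.~Ball and M.D.~Guerra Huam\'an, Test functions, Schur-Agler classes and transfer-function realizations: the matrix-valued setting, {\em Complex Anal. Oper. Theory} 7 (2013), 529--575.

\bibitem{BT} J.A.~Ball and T.T.~Trent, Unitary colligations, reproducing kernel Hilbert spaces, and Nevanlinna-Pick interpolation in several variables, {\em J. Funct. Anal.} 157 (1998), 1--61.

\bibitem{BM} L.~Berg and G.~Meinardus, Functional equations connected with the Collatz problem, {\em Results Math.} 25 (1994), 1--12.

\bibitem{Conway72} J.H.~Conway, Unpredictable iterations, in: {\em Proceedings of the 1972 Number Theory Conference}, Univ. of Colorado, Boulder, 1972, 49--52.

\bibitem{Conway87} J.H.~Conway, FRACTRAN: a simple universal programming language for arithmetic, in: {\em Open Problems in Communication and Computation}, Springer, 1987, 4--26.

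\bibitem{CD} M.J.~Crabb and A.M.~Davie, von Neumann's inequality for Hilbert space operators, {\em Bull. London Math. Soc.} 7 (1975), 49--50.

\bibitem{Davidson} K.R.~Davidson, When locally contractive representations are completely contractive, {\em J. Funct. Anal.} 128 (1995), 186--225.

\bibitem{vdD} L.~van den Dries and C.~Miller, Geometric categories and o-minimal structures, {\em Duke Math. J.} 84 (1996), 497--540.

\bibitem{DM} M.A.~Dritschel and S.~McCullough, Test functions, kernels, realizations and interpolation, in: {\em Operator Theory, Structured Matrices, and Dilations}, Theta, Bucharest, 2007, 153--179.

\bibitem{FNT} T.~Fritz, T.~Netzer, and A.~Thom, Can you compute the operator norm?, {\em Proc. Amer. Math. Soc.} 142 (2014), 4265--4276.

\bibitem{HW} M.~Hartz and Y.~Wang, On the Schur-Agler norm, arXiv:2602.14047.

\bibitem{Knese11} G.~Knese, Rational inner functions in the Schur-Agler class of the polydisk, {\em Publ. Mat.} 55 (2011), 343--357.

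\bibitem{Knese25} G.~Knese, Testing von Neumann inequalities with nilpotent matrices, arXiv:2501.15671.

\bibitem{MSZ} A.~Mehta, W.~Slofstra, and Y.~Zhao, Positivity is undecidable in tensor products of free algebras, arXiv:2312.05617.

\bibitem{Parrott} S.~Parrott, Unitary dilations for commuting contractions, {\em Pacific J. Math.} 34 (1970), 481--490.

\bibitem{Tarski} A.~Tarski, {\em A Decision Method for Elementary Algebra and Geometry}, 2nd ed., Univ. of California Press, 1951.

\bibitem{Var} N.Th.~Varopoulos, On an inequality of von Neumann and an application of the metric theory of tensor products to operators theory, {\em J. Funct. Anal.} 16 (1974), 83--100.

\bibitem{Triples} {\em Von Neumann inequality cannot hold up to a universal constant for commuting triples}, preprint, arXiv:2612.33651.

\end{thebibliography}

\end{document}
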